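\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\renewcommand{\subsection}[1]{\par\medskip\noindent\refstepcounter{subsection}{\bf (\arabic{section}\alph{subsection}) #1.}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\hat{\mathbb G}_m}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\MC}{\mathit{MC}}
\newcommand{\MWW}{\mathit{MWW}}
\newcommand{\odd}{\mathrm{odd}}
\newcommand{\hol}{\mathrm{hol}}

\title{Formal group laws and the quantum connection}
\author{Claude}
\date{Autonomous unpublished manuscript}

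\begin{document}

\begin{abstract}
Seidel attached a group-valued deformation functor to every closed monotone symplectic manifold, and identified the leading term of its $p$-th power map with a quantum Steenrod operation. We show that this functor is a commutative formal group law over $\bZ$ if the cohomology is torsion-free, and that it can be noncommutative otherwise. In the simply connected torsion-free case, we describe its logarithm to all orders: the $n$-th coefficient comes from an equivariant operation which is covariantly constant modulo $n$. As an application, the formal group of a hypersurface of bidegree $(1,2)$ in $\bC P^1\times\bC P^3$ is identified, over $\bZ$, with the square of the formal Picard group of an explicit genus one curve.
\end{abstract}

\maketitle

\section{Introduction}

The $p$-th power map of a formal group is a power series, and its degree $p$ term modulo $p$ is only the first of the invariants it contains. This paper is about the higher terms, for the formal group that arises from genus zero Gromov-Witten theory.

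\subsection{Background}
Let $X$ be a closed connected monotone symplectic manifold. Let $N$ be an adic ring, meaning a non-unital commutative ring which is complete for the filtration by its powers. Write $\MC(X;N)$ for the set of equivalence classes of odd Maurer-Cartan elements, with coefficients in $N$, for the quantum $A_\infty$-structure of $X$. Seidel \cite[Propositions 1.5 and 1.6]{Se} equipped this set with a group law $\bullet$. He showed that it is commutative if $N^3=0$, or if $N^4=0$ and $H^*(X;\bZ)$ is torsion-free. His main theorem \cite[Theorem 1.9]{Se} says that for $N=s\bF_p[s]/s^{p+1}$ and $\gamma=sx+O(s^2)$,
\begin{equation}\label{eq:seidel}
\gamma^{\bullet p}=Q\Xi_p(x)\,s^p,
\end{equation}
where $Q\Xi_p$ is a component of the quantum Steenrod operation. Seidel and Wilkins \cite{SW} proved that quantum Steenrod operations are covariantly constant for the quantum connection, which makes $Q\Xi_p$ computable in many cases.

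Later work relates quantum Steenrod operations to Fukaya categories \cite{Ch}, and those of divisor classes to $p$-curvature, as conjectured by J.~H.~Lee (see \cite{PS26,Re}). These results concern $\bZ/p$-symmetry and $\bF_p$-coefficients. We do not know of earlier results on the terms beyond \eqref{eq:seidel}.

\subsection{Representability and commutativity}
In \cite{Se}, the term ``formal group'' only means a functor to groups. Our first result says when it is one in the classical sense.

\begin{theorem}\label{th:law}
The functor $\MC(X)$ is given by a formal group law over $\bZ$ if and only if $H^*(X;\bZ)$ is torsion-free. In that case the law is commutative, with tangent space $H^{\odd}(X;\bZ)$. For arbitrary $X$, the group $\MC(X;N)$ is commutative if $N$ is a $\bQ$-algebra, or an $\bF_p$-algebra with $N^{p+1}=0$.
\end{theorem}

The last sentence was stated as an expectation in \cite[Section 1c]{Se}. The next result shows that its bound is sharp for $p=2$, and that the torsion hypothesis is needed for commutativity.

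\begin{theorem}\label{th:noncomm}
There are a smooth Fano variety $X$ and an $\bF_2$-algebra $N$, with $N^4=0$, such that $\MC(X;N)$ is not commutative.
\end{theorem}

\subsection{The logarithm}
Suppose that $V=H^*(X;\bZ)$ is torsion-free. Let $\Lambda=\bZ[H_2(X;\bZ)]$, with monomials $q^A$ of degree $2c_1(A)$. Keeping track of homology classes gives a formal group law $F_X$ over $\Lambda$, which specializes to $\MC(X)$ at $q^A=1$. Its logarithm $\ell$ determines all the power maps, by $[m]=\ell^{-1}\circ(m\ell)$. For $x\in V^{\odd}$, write
\begin{equation}\label{eq:log}
\ell(sx)=\sum_{n\geq1}a_n(x)\frac{s^n}{n},\qquad a_n(x)\in V^{\odd}\otimes\Lambda .
\end{equation}
In these terms, \eqref{eq:seidel} says that $a_p(x)\equiv Q\Xi_p(x)$ mod $p$ (Lemma \ref{th:ap}). For $h\in H^2(X;\bZ)$, the quantum connection on $V\otimes\Lambda[[t]]$ is
\[
\nabla_h=t\partial_h+h\ast,\qquad \partial_hq^A=(h\cdot A)q^A.
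\]
Our main theorem is a version, for every integer $n$, of the combination of \eqref{eq:seidel} and \cite{SW}.

\begin{theorem}\label{th:main}
Suppose that $X$ is simply connected and $H^*(X;\bZ)$ is torsion-free, and define $F_X$ using a perfect Morse function. For each $x\in V^{\odd}$ and $n\geq1$ there is an odd $\Lambda[[t]]$-linear endomorphism $\Phi_n(x)$ of $V\otimes\Lambda[[t]]$ such that
\begin{align}
&\Phi_n(x)|_{t=0}=a_n(x)\ast,\label{eq:constant}\\
&\nabla_h\circ\Phi_n(x)\equiv\Phi_n(x)\circ\nabla_h \pmod n\quad\text{for all }h\in H^2(X;\bZ).\label{eq:flat}
\end{align}
It is given by equivariant counts of cylinders with $n$ copies of $x$ inserted along a circle.
\end{theorem}

The construction is modelled on the cyclic open-closed map for the diagonal, and \eqref{eq:flat} on the compatibility of such maps with connections \cite{GPS,Hu,PS23,GS}. We give a direct proof which does not use those results. In algebraic geometry, the analogue of \eqref{eq:flat} is Katz's observation that expansion coefficients of differential forms solve Picard-Fuchs equations modulo $n$ \cite{Ka}.

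\subsection{Complete computations}
For the cubic and quartic threefolds, $Q\Xi_p$ vanishes \cite[Section 9e]{Se}. Theorem \ref{th:main} gives much more.

\begin{corollary}\label{th:additive}
Let $X\subset\bC P^{m+1}$ be a smooth Fano hypersurface of odd dimension $m\geq3$, degree $d$, and index $r=m+2-d$. Suppose that
\[
\Delta=d\prod_{j=1}^{d-1}\Big(jr-\frac{d(m-1)}2\Big)
\]
is nonzero. Then $\MC(X)$ is isomorphic to an additive formal group over $\bZ[1/\Delta]$. For the cubic and quartic threefolds, $\Delta=-3$ and $-24$, respectively.
\end{corollary}

Next, take the principal example of \cite{Se}. There, $Q\Xi_p$ was found to be the Hasse invariant of the curve
\begin{equation}\label{eq:curve}
C=\{x_0^2+x_1^2+x_2x_3=x_0x_1+x_2^2+x_3^2=0\}\subset\mathbb P^3_{\bZ},
\end{equation}
whose Jacobian has conductor $15$.

\begin{theorem}\label{th:elliptic}
Let $X\subset\bC P^1\times\bC P^3$ be a smooth hypersurface of bidegree $(1,2)$. Then $\MC(X)\cong F_C\times F_C$ over $\bZ$, where $F_C$ is the formal Picard group of \eqref{eq:curve}. Explicitly, $F_C$ has logarithm
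\[
\sum_{n\geq1}\pi_{n-1}\frac{s^n}{n},\qquad
\pi_m=\sum_{d_1+2d_2=m}\Big(\frac{m!}{d_1!\,(d_2!)^2}\Big)^2 .
\]
\end{theorem}

For instance, at $p=7,23,31$ the right hand side of \eqref{eq:seidel} is zero. At those primes $C$ is smooth and supersingular, so the $p$-th power map of each factor begins, modulo $p$, with a nonzero multiple of $s^{p^2}$.

\begin{remark}
We do not obtain a formula for $\MC(X)$ in terms of Gromov-Witten invariants for every $X$. The proof of Theorem \ref{th:elliptic} uses a second Novikov variable to degenerate the formal group. In particular, it does not settle the conjecture on the intersection of two quadrics in \cite[Section 9e]{Se}. Nor do we prove anything about Fukaya categories.
\end{remark}

\subsection{Structure of the paper}
Section \ref{sec:mc} is algebraic, and proves Theorem \ref{th:law}. Section \ref{sec:cyclic} constructs $\Phi_n(x)$. Section \ref{sec:compute} contains the computations, and Section \ref{sec:noncomm} the noncommutative example. We take the construction of $\MC(X)$ from \cite{Se}, and use the standard transversality, compactness and gluing theory for monotone manifolds without reproving it.

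\section{Maurer-Cartan theory}\label{sec:mc}

The group structure forces all Maurer-Cartan elements to have the same deformation complex. We use this to show that the deformation problem is unobstructed, as in Cartier's proof that group schemes in characteristic zero are smooth.

\subsection{Conventions}
We use the model from \cite[Section 7]{Se}. Thus $H$ is a $C^2$-small Morse function, $J$ is a time-independent compatible almost complex structure, and $\cC$ is the Morse complex, which is also the Floer complex. Operations count solutions of inhomogeneous Cauchy-Riemann equations on punctured planes, with output at $\infty$. The associahedra $S_d$ give the $A_\infty$-operations $\mu^d$, and the colored multiplihedra $\MWW_{d_1,d_2}$ give operations $\beta^{d_1,d_2}$, with $\beta^{1,0}=\beta^{0,1}=\mathit{id}$. The identification of Floer and Morse cohomology is the isomorphism of \cite{PSS}, for rotation-invariant data. It turns the pair-of-pants product and the cap action into the quantum product.

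Each solution extends continuously to a sphere, and we weight it by $q^A$, where $A$ is its homology class. Since classes add under gluing, the constructions of \cite{Se} are valid over $\Lambda$. The differential $\mu^1$ does not involve $q$. For Maurer-Cartan elements, set
\begin{align*}
\delta_{\gamma,\tilde\gamma}(c)&=\textstyle\sum\mu(\gamma,\dots,\gamma,c,\tilde\gamma,\dots,\tilde\gamma),\\
\gamma\bullet\gamma'&=\textstyle\sum\beta(\gamma,\dots,\gamma;\gamma',\dots,\gamma'),
\end{align*}
summing over all numbers of insertions. The elements $\gamma,\tilde\gamma$ are equivalent if $\gamma-\tilde\gamma=\delta_{\gamma,\tilde\gamma}(b)$ for some even $b\in\cC\otimes N$. We need the following facts from \cite[Sections 4 and 7]{Se}.
\begin{itemize}
\item[(F1)] The product $\bullet$ makes $\MC(X;N)$ into a group with neutral element $0$, which is commutative if $N^3=0$. Different auxiliary data give isomorphic functors, by isomorphisms whose linear term is the identity on cohomology.
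\item[(F2)] Every Maurer-Cartan element equals $0\bullet\gamma'$ for some Maurer-Cartan element $\gamma'$.
\item[(F3)] The map $c\mapsto\sum\beta(\gamma,\dots,\gamma,c,\tilde\gamma,\dots,\tilde\gamma;\gamma',\dots,\gamma')$ is a chain map from $\delta_{\gamma,\tilde\gamma}$ to $\delta_{\gamma\bullet\gamma',\tilde\gamma\bullet\gamma'}$, and is the identity modulo $N$.
\end{itemize}

\subsection{Minimal models}
Let the ground ring $k$ be either a field, with $q^A=1$, or else $\Lambda$, in which case we assume that $H^*(X;\bZ)$ is torsion-free. In both cases $\cC\otimes k$ splits into $V_k=H^*(X;k)$ and a contractible complex. Homological perturbation (see e.g.\ \cite{Ma}) gives an $A_\infty$-structure on $V_k$ with $\mu^1=0$, as well as $A_\infty$-homomorphisms
\[
I:V_k\longrightarrow\cC\otimes k,\qquad R:\cC\otimes k\longrightarrow V_k,
\]
with $RI=\mathit{id}$, and a homotopy between $IR$ and the identity. Their components with $d$ inputs are universal integral expressions in the splitting and $\mu^1,\dots,\mu^d$. The induced maps $I_*,R_*$ are inverse bijections on equivalence classes of Maurer-Cartan elements.

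\begin{lemma}\label{th:minimal}
Let $N$ be an adic $k$-algebra, and $\gamma\in V_k^{\odd}\otimes_kN$ a Maurer-Cartan element. Then $\delta_{\gamma,\gamma}=0$ on $V_k\otimes_k(k\oplus N)$, and $\gamma$ is equivalent only to itself. If $k$ has no $\bZ$-torsion, every element of $V_k^{\odd}\otimes_kN$ is Maurer-Cartan.
\end{lemma}

\begin{proof}
By (F2), write $I_*\gamma=0\bullet\gamma'$. By (F3), we get a chain map from $\mu^1=\delta_{0,0}$ to $\delta_{I_*\gamma,I_*\gamma}$. Precompose it with $I^1$, and postcompose it with the linearization of $R_*$ at $I_*\gamma$. The result is an endomorphism of $V_k\otimes_k(k\oplus N)$ which is a chain map from the zero differential to $\delta_{\gamma,\gamma}$. It is the identity modulo $N$, hence invertible. Therefore $\delta_{\gamma,\gamma}=0$.

Suppose that $\gamma-\tilde\gamma=\delta_{\gamma,\tilde\gamma}(b)$. If $\gamma\equiv\tilde\gamma$ mod $N^j$, the right hand side is congruent to $\delta_{\gamma,\gamma}(b)=0$ mod $N^{j+1}$, because $b$ has coefficients in $N$. By induction, $\gamma=\tilde\gamma$.

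Finally, take a basis $(x_i)$ of $V_k^{\odd}$, put $\gamma=\sum s_ix_i$, and consider the power series $\kappa=\sum_d\mu^d(\gamma,\dots,\gamma)$. Suppose that its lowest nonzero homogeneous part $\kappa_m$ has degree $m$. Then $\gamma$ is Maurer-Cartan modulo $(s)^m$, so
\[
\partial\kappa/\partial s_i=\delta_{\gamma,\gamma}(x_i)\equiv0\pmod{(s)^m}.
\]
Thus all derivatives of $\kappa_m$ vanish. Euler's identity gives $m\kappa_m=0$, which is impossible if $k$ has no $\bZ$-torsion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:law}]
For $k=\Lambda$ or $\bQ$, Lemma \ref{th:minimal} identifies $\MC(X;N)$ with $V_k^{\odd}\otimes_kN$. The product is then a formal group law,
\begin{equation}\label{eq:fgl}
F_X(\gamma,\gamma')=R_*(I_*\gamma\bullet I_*\gamma').
\end{equation}
Its Lie algebra is abelian, by (F1). Over a $\bQ$-algebra, a formal group law is determined up to strict isomorphism by its Lie algebra \cite[Section 14]{Ha}. Hence $F_X$ is commutative over $k\otimes\bQ$, and therefore over $k$. Conversely, suppose that $\MC(X)$ is a formal group law of dimension $g$. Taking $N^2=0$ gives $H^{\odd}(X;\bZ)\cong\bZ^g$ and $H^{\odd}(X;\bF_p)\cong\bF_p^g$ for all $p$. By the universal coefficient theorem, there is no torsion.

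For $k=\bF_p$, the Lemma shows that $\MC(X)$ is the formal group scheme with coordinate ring $\bF_p[[s_i]]/(\kappa)$. Let $\mathfrak m$ be the maximal ideal, and $\mathfrak m^{[p]}$ the ideal generated by the $s_i^p$. The Frobenius kernel, defined by $\mathfrak m^{[p]}$, is dual to the restricted enveloping algebra of an abelian Lie algebra, so it is commutative. The commutator map is also trivial if either argument is trivial. It therefore pulls back $\mathfrak m$ into $\mathfrak m^{[p]}\hat\otimes\mathfrak m+\mathfrak m\hat\otimes\mathfrak m^{[p]}$. Any pair of $N$-valued points sends this ideal into $N^{p+1}$.
\end{proof}

\subsection{The logarithm}
Return to the torsion-free case. Differentiating $\ell(F_X(\gamma,\gamma'))=\ell(\gamma)+\ell(\gamma')$ at $\gamma'=0$ gives
\begin{equation}\label{eq:dlog}
d\ell_\gamma=P_\gamma^{-1},\qquad P_\gamma=(\partial F_X/\partial\gamma')(\gamma,0).
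\end{equation}
So $d\ell$ has coefficients in $\Lambda$, which justifies \eqref{eq:log}. For homogeneous $x$, the degree of $a_n(x)$ is $n(|x|-1)+1$.

\begin{lemma}\label{th:ap}
After setting $q^A=1$, one has $a_p(x)\equiv Q\Xi_p(x)$ mod $p$.
\end{lemma}

\begin{proof}
Work over $\bZ_{(p)}[s]/s^{p+1}$. By \eqref{eq:seidel}, $[p](sx)=pf(s)+ys^p$, where $f(0)=0$ and $y$ lifts $Q\Xi_p(x)$. The terms of $\ell$ of degree $<p$ are $p$-integral, and those of degree $p$ have denominator at most $p$. Hence $\ell([p](sx))\equiv ys^p$ mod $p$. The same expression equals $p\ell(sx)\equiv a_p(x)s^p$.
\end{proof}

\section{Cyclic operations}\label{sec:cyclic}

This section proves Theorem \ref{th:main}. We define the operations, identify their constant term, and then derive \eqref{eq:flat} by computing the variation of a holonomy in two ways.

\subsection{Parameter spaces}
If $\dim_{\bR}X\leq4$, then $V^{\odd}=0$. Otherwise, a perfect Morse function exists by \cite{Sm}. So we may assume that $\cC=V$ and $\mu^1=0$. Fix $x\in V^{\odd}$. Lemma \ref{th:minimal}, applied to $\gamma=sx$, says that for all $j\geq1$ and $c\in V$,
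\begin{equation}\label{eq:vanish}
\mu^j(x,\dots,x)=0,\qquad \sum_{i=0}^{j-1}\mu^j(\overbrace{x,\dots,x}^{i},c,x,\dots,x)=0.
\end{equation}
Since $x$ does not involve $q$, these identities hold separately for each homology class.

We also require Floer trajectories of index $2$ to be regular. This can be achieved by \cite[Theorem 7.4]{FHS} and \cite[Section 7]{HS}, because such a trajectory is either a gradient flow line or simple. Indeed, a simple time-dependent trajectory has index $\geq2$ and positive Chern number, so its multiple covers have index $\geq4$.

Let $\tilde W_n$, $n\geq1$, be the space of distinct points $z_0,\dots,z_{n-1}$ on the unit circle, in anticlockwise cyclic order, compactified by letting colliding points bubble off into associahedra. The locus $z_0=1$ is the cyclohedron $W_n$. It has one boundary face $W_{n-j+1}\times S_j$ for each run of $j\geq2$ cyclically consecutive points. To a configuration we associate the plane punctured at $0$ and the $z_i$, all of which are inputs.

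Let $S^1$ act diagonally on $S^\infty\times\tilde W_n$, where $S^\infty\subset\bC^\infty$ has coordinates $(w_0,w_1,\dots)$. Cyclic relabelling is a free action of $\bZ/n$ on
\[
(S^\infty\times\tilde W_n)/S^1=S^\infty\times W_n .
\]
Choose inhomogeneous terms over $S^\infty\times\tilde W_n$ which are invariant under rotation and relabelling, and which use the data defining $\mu^j$ on the bubbles. This is possible because $H$ and $J$ are time-independent, so that ends can be rotated \cite[Section 7b]{Se}. The actions are free, so a generic choice, made by induction on $n$ and $k$, is regular over both $S^{2k+1}\times W_n$ and $B^{2k}\times W_n$. Here
\[
B^{2k}=\{w\in S^{2k+1}:w_k\geq0\},\qquad\partial B^{2k}=S^{2k-1}.
\]
Count isolated solutions with inputs $c_i$ at $z_i$, and regard the result as an operator from the input at $0$ to the output. The two parameter spaces give, respectively,
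\[
\sigma^k_n(c_0,\dots,c_{n-1}),\ \alpha^k_n(c_0,\dots,c_{n-1})\ \in\ \mathit{End}(V)\otimes\Lambda .
\]

As for $\mu^d$ and $\beta^{d_1,d_2}$ \cite[Section 4]{Se}, the sign convention pairs the position coordinate of each $z_i$ with the orientation line of its input. Reordering inputs then produces Koszul signs for the reduced degrees $|c|-1$. Since $x$ has even reduced degree, copies of $x$ contribute no signs, and relabelling preserves orientations when all inputs on the circle are $x$. We fix the overall sign so that $\alpha^0_1(y)=y\ast$ for odd $y$.

From now on, sums and integrals over moduli spaces are weighted by $q^A$ and by the coefficients of the inputs in the basis of critical points. A Floer trajectory breaking off at $z_i$ is treated as a bubble with $j=1$ inputs.

\begin{lemma}\label{th:sigma}
$\sigma^k_n(c,x,\dots,x)=0$ for all $c\in V$.
\end{lemma}

\begin{proof}
Consider the one-dimensional moduli spaces over $B^{2k+2}\times W_n$. The boundary of the ball contributes the expression in question. Flow lines breaking off at $0$ or $\infty$ cancel, since $\mu^1=0$. Bubbles not containing $z_0$ cancel by the first part of \eqref{eq:vanish}, and those containing $z_0$ by the second part.
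\end{proof}

\subsection{The constant term}

\begin{lemma}\label{th:constant}
$\alpha^0_n(x,\dots,x)=a_n(x)\ast$.
\end{lemma}

\begin{proof}
Take $n\geq1$ unlabelled points anywhere on the unit circle, with inputs $x$. Add a puncture at $e^{-r}$, $0<r<\infty$, with input $y\in V^{\odd}$, and keep the ends at $0$ and $\infty$. To compactify at $r=0$, magnify a neighbourhood of the circle by $1/r$. Clusters of points at distance $O(r)$ from each other become mid-scale screens, in the sense of \cite[Section 3d]{Se}. The points on the circle have the first color, and the additional puncture has the second. This is the same local model as for the degenerations of $\MWW_{n,1}$ with a large-scale screen, except that the root screen now lies in a cyclohedron. The faces at $r=0$ are therefore
\begin{equation}\label{eq:faces}
W_j\times\MWW_{d_0,1}\times\MWW_{d_1,0}\times\dots\times\MWW_{d_{j-1},0},
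\end{equation}
where $d_0\geq0$, the other $d_i$ are positive, and $\sum d_i=n$. On them we use the data that define $\alpha^0_j$ and $\beta$. At $r=\infty$, a pair-of-pants splits off at $0$, and on the remaining component we use the data over $\{w=(1,0,\dots)\}\times\tilde W_n$. Extend these choices generically to the interior, using the data of $\mu$ when points on the circle collide.

Now count boundary points of the one-dimensional moduli spaces. Collisions and breaking of flow lines cancel by \eqref{eq:vanish}. The face $r=\infty$ contributes $\pm\frac1n\sigma^0_n(x,\dots,x)\circ(y\ast)$, which is zero by Lemma \ref{th:sigma}. So the faces \eqref{eq:faces} add up to zero. Put $\gamma=sx$, and recall that $\gamma\bullet0=\gamma$ and $P_\gamma y=\sum\beta(\gamma,\dots,\gamma;y)$. We have shown that the left hand side of
\[
\sum_{j\geq1}\alpha^0_j(P_\gamma y,\gamma,\dots,\gamma)=y\ast
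\]
contains no positive powers of $s$, which proves that identity. By linearity, we may take $y=d\ell_\gamma(x)=\sum_na_n(x)s^{n-1}$. Then $P_\gamma y=x$ by \eqref{eq:dlog}, and we compare coefficients.
\end{proof}

\subsection{Holonomy}
Fix $h\in H^2(X;\bZ)$. The critical points and isolated flow lines form a graph $\Gamma\subset X$. Choose a line bundle with Chern class $h$, and a unitary connection which is trivial, in a fixed trivialization, near $\Gamma$. Let $\Omega$ be its Chern form.

For a solution $u$, the ray from $0$ to $\infty$ with angle $2\pi\theta$ has a holonomy $\hol_\theta(u)\in\bR/\bZ$. It is defined even if the ray passes through a puncture, because the connection is trivial near critical points. We normalize it so that $\hol_{\theta'}-\hol_\theta$ is the integral of $u^*\Omega$ over the sector from $\theta$ to $\theta'$. Write $z_i=e^{2\pi\sqrt{-1}\,\theta_i}$.

Inside a bubble $v$ with $j$ inputs, the ray through the $i$-th input becomes the vertical line through that point. Let $g_i(v)\in\bR$ be the integral of $v^*\Omega$ over the half-plane to the left of that line. This lifts the holonomy along the line. In particular, $\hol_{\theta_0}$ extends continuously to broken solutions. Put $g=g_1+\dots+g_j$, and let $K_j\in V\otimes\Lambda\otimes\bR$ be the count defining $\mu^j(x,\dots,x)$, with the additional weight $g(v)$.

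\begin{lemma}\label{th:bubble}
The integral of $dg$ over the one-dimensional moduli spaces of bubbles with inputs $(x,\dots,x)$ is zero, for each $j$ and each output.
\end{lemma}

\begin{proof}
The integral is the sum of the values of $g$ on the boundary. A boundary point consists of $v'$, with $j'$ inputs, and $v''$, with $j''$ inputs, attached to the $m$-th input of $v'$. There,
\[
g=g(v')+(j''-1)g_m(v')+(j'-m)\,h\cdot[v'']+g(v'').
\]
Fix $v'$, $m$, $j''$ and the class of $v''$. Then the first three terms are constant, and summing over $v''$ gives zero by the first part of \eqref{eq:vanish}. The last term adds up to
\[
\sum_{j'+j''=j+1}\ \sum_m\mu^{j'}(\overbrace{x,\dots,x}^{m-1},K_{j''},x,\dots,x),
\]
which vanishes by the second part of \eqref{eq:vanish}.
\end{proof}

Fix $n$, and abbreviate $\alpha^k=\alpha^k_n(x,\dots,x)$. Let $\cM^k$ be the union of the compactified one-dimensional moduli spaces over $S^{2k+1}\times W_n$, with inputs $(x,\dots,x)$. Set
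\[
T^k=\int_{\cM^k}d\,\hol_{\theta_0}\in\mathit{End}(V)\otimes\Lambda\otimes\bR,\qquad T^{-1}=0.
\]
The signs $\pm$ in the next two Lemmas depend only on $k$ and $n$.

\begin{lemma}\label{th:commutator}
$T^{k-1}=\pm[h\ast,\alpha^k]$ for all $k\geq0$.
\end{lemma}

\begin{proof}
Take the two-dimensional moduli spaces over $B^{2k}\times W_n$. Adding broken solutions turns them into surfaces with corners. The only remaining limits consist of an isolated solution together with a sphere of Chern number one. Such spheres sweep out a compact set of codimension two which misses the critical points. Generically, no isolated solution meets that set along the ray through $z_0$. Near these limits, $\hol_{\theta_0}$ is therefore close to one of finitely many values, and $d\,\hol_{\theta_0}$ is exact. By Stokes' theorem, its integral over the boundary is zero.

The face over $\partial B^{2k}$ contributes $T^{k-1}$. Each other face is a product of a zero-dimensional and a one-dimensional space, and the holonomy is the sum of contributions from the two factors. If the main component is the one that varies, summing over the isolated bubbles or flow lines gives zero, by \eqref{eq:vanish}. If a bubble varies and does not contain $z_0$, the holonomy is constant. If it does contain $z_0$, we sum over the $j$ possible positions of $z_0$ in the bubble, and get zero by Lemma \ref{th:bubble}.

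This leaves the families of index $2$ trajectories breaking off at $0$ or $\infty$. In such a family, the lines $\bR\times\{\mathit{point}\}$ sweep out a two-chain with boundary in $\Gamma$. The variation of holonomy is the integral of $\Omega$ over that chain, which is its intersection number with a cycle dual to $h$ and disjoint from $\Gamma$. These numbers define the cap action of $h$, so they give $h\ast$. The two ends occur with opposite signs, since translation of the trajectory points outwards at one and inwards at the other. Their total is $\pm[h\ast,\alpha^k]$.
\end{proof}

\begin{lemma}\label{th:derivative}
$T^k\in\pm\partial_h\alpha^k+n\,\mathit{End}(V)\otimes\Lambda$ for all $k\geq0$.
\end{lemma}

\begin{proof}
By regularity over $S^{2k-1}$, we have $w_k\neq0$ on $\cM^k$. Use rotation to normalize $w_k>0$, instead of $z_0=1$. The angles $\theta_i$ are then functions $\cM^k\to\bR/\bZ$. The points where $\theta_0=0$ are precisely the solutions counted by $\alpha^k$. They are transverse crossings in the interior of $\cM^k$, and the direction of crossing gives their sign, up to an overall $\pm$.

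Pass to the free quotient $\bar\cM=\cM^k/(\bZ/n)$. Away from the crossings, represent the angles by $\theta_i\in(0,1)$, and let $G(u)$ be the sum over $i$ of the integrals of $u^*\Omega$ over the sectors from $0$ to $\theta_i$. Then
\[
\textstyle\sum_i\hol_{\theta_i}=n\,\hol_0+G\quad\text{in }\bR/\bZ.
\]
When one angle passes from $1$ to $0$, the function $G$ jumps by $-h\cdot A$. Such crossings in $\bar\cM$ correspond bijectively to the points of $\cM^k$ with $\theta_0=0$. Hence
\begin{equation}\label{eq:three}
T^k=\int_{\bar\cM}\sum_id\,\hol_{\theta_i}
=n\int_{\bar\cM}d\,\hol_0+\sum_{\partial\bar\cM}G\ \pm\ \partial_h\alpha^k.
\end{equation}

A boundary point consists of a main component $u'$ and either a bubble $v$, attached at a nonzero angle, or an isolated flow line at $0$ or $\infty$. In both cases, $\hol_0$ depends only on $u'$. By \eqref{eq:vanish}, the boundary points with given $u'$ have total weight zero. So the boundary values of $\hol_0$ cancel in $\bR/\bZ$, which means that $\int_{\bar\cM}d\,\hol_0$ has integer coefficients.

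Flow lines do not contribute to $G$, so those boundary points also cancel in the middle term of \eqref{eq:three}. At a boundary point with a bubble $v$ having $j$ inputs, $G$ is the sum of $g(v)$ and a quantity depending only on $u'$, $j$ and $[v]$. The latter cancels by \eqref{eq:vanish}. What remains of the middle term is
\[
\pm\textstyle\sum_j\sigma^k_{n-j+1}(K_j,x,\dots,x),
\]
which is zero by Lemma \ref{th:sigma}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Lemmas \ref{th:commutator} and \ref{th:derivative} give $[h\ast,\alpha^0]=0$ and
\[
\partial_h\alpha^k\pm[h\ast,\alpha^{k+1}]\equiv0\pmod n,
\]
with signs independent of $h$. For a suitable choice of signs, the series $\Phi_n(x)=\alpha^0\pm t\alpha^1\pm t^2\alpha^2\pm\cdots$ therefore satisfies \eqref{eq:flat}. Lemma \ref{th:constant} gives \eqref{eq:constant}.
\end{proof}

\section{Computing the formal group}\label{sec:compute}

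Write $f=\Phi_n(x)(1)\in V^{\odd}\otimes\Lambda[[t]]$, so that $f|_{t=0}=a_n(x)$. By \eqref{eq:flat}, any differential equation with integer coefficients satisfied by $1$ is satisfied by $f$ modulo $n$. For hypersurfaces in projective space, that is all we need. For Theorem \ref{th:elliptic}, we also need an initial condition.

\subsection{Hypersurfaces}

\begin{proof}[Proof of Corollary \ref{th:additive}]
Let $h$ be the hyperplane class. Set $D=\nabla_h$ if $r>1$, and $D=\nabla_h+d!\,q$ if $r=1$. It is known \cite{Gi1,Sh} that $D$ acts on $V^{\odd}\otimes\Lambda[[t]]$ as $t\partial_h$, and that
\[
D^{m+1}1=dq\prod_{j=1}^{d-1}(dD+jt)\,1 .
\]
Apply $\Phi_n(x)$ and take the coefficient of $t^{d-1}$. Since $d-1<m+1$, this gives $d\prod_j(d\partial_h+j)\,a_n(x)\equiv0$ mod $n$. For degree reasons, $a_n(x)$ only involves the power $q^k$ with $rk=(n-1)(m-1)/2$. Multiplying by $r^{d-1}$, we get $\Delta\,a_n(x)\equiv0$ mod $n$. So $\ell(sx)$ is integral over $\bZ[1/\Delta]$.

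For a basis $(x_1,\dots,x_g)$ of $V^{\odd}$, the expression $(s_1x_1)\bullet\dots\bullet(s_gx_g)$ is an integral change of coordinates. In the new coordinates the logarithm is $\sum_i\ell(s_ix_i)$, which is an isomorphism to the additive group over $\bZ[1/\Delta]$.
\end{proof}

\subsection{A Picard-Fuchs congruence}
For the rest of this section, $X$ is as in Theorem \ref{th:elliptic}. Let $h_1,h_2$ be the hyperplane classes of $\bC P^1$ and $\bC P^3$, with corresponding variables $q_1,q_2$ and derivations $\partial_1,\partial_2$. Then $c_1(X)=h_1+2h_2$. The odd cohomology is $H^3(X;\bZ)\cong\bZ^2$. By \cite[Section 9e]{Se} and the divisor axiom,
\begin{equation}\label{eq:odd}
h_1\ast x=-q_1x,\qquad h_2\ast x=0\qquad\text{for }x\in H^3(X;\bZ).
\end{equation}
For degree reasons, $a_n(x)$ is $q_1^{n-1}$ times a Laurent polynomial in $z=q_2/q_1^2$. We regard $F_X$ as a formal group law over $\bZ[z^{\pm1}]$ by setting $q_1=1$. Put
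\[
\vartheta=z\,d/dz,\qquad\cP=\vartheta^2-4z(2\vartheta+1)^2.
\]

\begin{lemma}\label{th:pf}
$\cP a_n(x)\equiv0$ mod $n$, for all $n$ and $x$.
\end{lemma}

\begin{proof}
By Givental's theorem \cite{Gi2}, the $J$-function of $X$ is $e^{-q_1/t}\mathcal I$, where
\[
\mathcal I=\sum_{d_1,d_2\geq0}q_1^{d_1+h_1/t}q_2^{d_2+h_2/t}
\frac{\prod_{k=1}^{d_1+2d_2}(h_1+2h_2+kt)}{\prod_{k=1}^{d_1}(h_1+kt)^2\prod_{k=1}^{d_2}(h_2+kt)^4}.
\]
With $D_i=t\partial_i$ and $K=D_1+2D_2$, the series $\mathcal I$ is annihilated by
\begin{equation}\label{eq:operators}
D_1^2-q_1(K+t),\qquad D_2^2(2D_2-D_1+q_1)-4q_2(K+t).
\end{equation}
For the first operator this is immediate, as is the relation $D_2^4\mathcal I=Kq_2(K+t)\mathcal I$. Together, these show that $K$ times the second operator annihilates $\mathcal I$. Now $K$ is invertible on each term with $(d_1,d_2)\neq0$, and the remaining term vanishes because $h_2^2(2h_2-h_1)=0$.

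It follows that the operators \eqref{eq:operators}, with $D_1=\nabla_{h_1}+q_1$ and $D_2=\nabla_{h_2}$, annihilate $1$. By \eqref{eq:odd}, these $D_i$ act on odd cohomology as $t\partial_i$. Apply $\Phi_n(x)$, and use the first equation to eliminate $(K+t)f$ from the second:
\[
t^2\partial_2^2(2t\partial_2-t\partial_1+q_1)f\equiv4q_2q_1^{-1}t^2\partial_1^2f\pmod n.
\]
The coefficient of $t^2$ says that $\partial_2^2a_n(x)\equiv4z\,\partial_1^2a_n(x)$. It remains to substitute $\partial_2=\vartheta$ and $\partial_1=n-1-2\vartheta$.
\end{proof}

\subsection{Degeneration to the multiplicative group}
By an $n$-bud we mean a commutative formal group law modulo terms of degree $>n$. An isomorphism is strict if its linear term is the identity.

\begin{proposition}\label{th:cusp}
For every $n$, the $n$-bud of $F_X$ is strictly isomorphic, over $\bZ[z^{\pm1}]$, to a bud defined over $\bZ[z]$ whose reduction at $z=0$ is isomorphic to the $n$-bud of $\Gm^2$.
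\end{proposition}

The manifold $X$ is the blowup of $\bC P^3$ along an elliptic curve, with exceptional divisor $E\cong\bC P^1\times T^2$. The multiplicative groups will come from local systems on $E$. We have $[E]=2h_2-h_1$, so
\begin{equation}\label{eq:adjunction}
c_1(X)+[E]=4h_2 .
\end{equation}
Put $e=-h_1|E$. Cup product with $e$ is an isomorphism $H^1(E)\to H^3(E)$. Restriction $H^3(X)\to H^3(E)$ is also an isomorphism, since its composition with the Gysin isomorphism $H^1(E)\to H^3(X)$ is $\eta\mapsto\eta\smile e$.

\begin{lemma}\label{th:local}
Given $n$, one can choose the auxiliary data, and a tubular neighbourhood $U$ of $E$, with the following properties.
\begin{itemize}
\item[(i)] The critical points in $U$ lie on $E$. They span a quotient complex $\cD$ of $\cC$, which is a Morse complex of $E$.
\item[(ii)] Every solution with at most $n+3$ inputs, in a moduli space of dimension $\leq1$ used for $\mu$ or $\beta$, has $h_2\cdot A\geq0$.
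\item[(iii)] If such a solution has $h_2\cdot A=0$ and output on $E$, it lies in $U$.
\end{itemize}
\end{lemma}

\begin{proof}
We adapt an idea from \cite[Section 7d]{Se}. Start with reference data, which need not be regular. Choose $J$ so that $E$ is an almost complex submanifold. Choose $H$ so that its Hamiltonian vector field $Z_H$ is tangent to $E$. Near each critical point on $E$, require Darboux coordinates $(y,v)\in\bC^2\times\bC$ in which $E=\{v=0\}$, $J$ is standard, and $H=H(y,0)+\kappa|v|^2/2$ with $\kappa>0$. The downward gradient flow preserves $E$ and contracts the normal direction at those points. It can be made Morse-Smale, and then (i) holds for small $U$.

As inhomogeneous terms take $(Z_H\otimes\lambda)^{0,1}$, where $\lambda$ is a real one-form equal to the angular form on ends and necks. Choose $\lambda$ consistently over the finitely many compact parameter spaces involved. The energy identity bounds the symplectic area of any solution from below by a constant times $-\|H\|_{C^0}$. After scaling down $H$, monotonicity therefore gives $c_1(A)\geq0$.

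Let $u$ be a solution or Floer trajectory not contained in $E$. Its intersections with $E$ are positive, as one sees by passing to the graph. Near a puncture with limit on $E$, the function $e^{\kappa\tau}v$ is holomorphic, where $\tau$ is the longitudinal coordinate on the end. Since $\kappa$ is small, it extends over the puncture. At the output, where $\tau\to-\infty$, the extension vanishes. Hence $E\cdot A\geq0$, with strict inequality if the output is on $E$. By \eqref{eq:adjunction}, the same holds for $h_2\cdot A$. A nonconstant holomorphic sphere not contained in $E$ also has $h_2\cdot A>0$, whereas every component contained in $E$ has $h_2\cdot A=0$.

So any broken solution with sphere bubbles has $h_2\cdot A\geq0$. If equality holds and the output is on $E$, then, working from the output towards the inputs, we find that all components lie in $E$. By Gromov compactness, (ii) and (iii) hold for all sufficiently close regular data, and (i) persists. Extend those data arbitrarily to operations with more inputs.
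\end{proof}

\begin{proof}[Proof of Proposition \ref{th:cusp}]
By (F1), we may use the data from Lemma \ref{th:local}. By (ii), the operations with at most $n+3$ inputs are defined over $\bZ[z]$. So are the corresponding components of $I$, $R$ and the homotopy, and hence the $n$-bud of \eqref{eq:fgl}. From now on, set $z=0$, consider rings with $N^{n+1}=0$, and write $G_0(N)$ for the resulting group.

By (iii), the operations descend to $\cD$. They can moreover be twisted by characters $\rho:H_1(E)\to1+N$. To do that, join each critical point on $E$ to a base point. For a solution in $U$, a path in the domain from the $i$-th input to the output then defines a class in $H_1(U)=H_1(E)$. This class does not depend on the path, since the solution extends to a sphere. Weighting by the values of characters $\rho_i$ on these classes gives operations
\[
\cD_{\rho_1}\otimes\dots\otimes\cD_{\rho_d}\longrightarrow\cD_{\rho_1\cdots\rho_d},
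\]
where $\cD_\rho=\cD\otimes(\bZ\oplus N)$ is the Morse complex with local coefficients. The weights are multiplicative under gluing, so these operations satisfy the same relations as before.

Denote the induced product on $H^*(\cD)=H^*(E)$ by a dot, and let $e^m$ be the powers of $e$ for that product. Restriction from $X$ is multiplicative. Hence, by \eqref{eq:odd}, $e$ acts as the identity on $H^3(E)$. For $\eta\in H^1(E)$, the first order variation of the Morse differential in the direction $\rho=1+\eta$ induces cup product with $\pm\eta$. Since $\cD_\rho\otimes\cD\to\cD_\rho$ is a chain map, we get $(\eta\smile1)\cdot e^m=\eta\smile(1\cdot e^m)$. That is, $\eta\cdot e^m=\eta\smile e^m$. It follows that
\begin{equation}\label{eq:e}
H^{\odd}(E)\cdot e=H^3(E),\qquad\eta\smile e^m=\eta\smile e\quad(m\geq1).
\end{equation}

For a Maurer-Cartan element $\gamma$, write $\gamma\sim\rho$ if there is an even $b\in\cD_\rho$ with $\delta_{\gamma,0}(b)=0$, whose reduction modulo $N$ represents $e^m$ for some $m\geq1$. Think of $b$ as a closed morphism from $0$ to $\gamma$, twisted by $\rho$. Morphisms are composed using $\mu$ with Maurer-Cartan insertions. After adjoining a unit, an equivalence is a closed morphism which is the identity modulo $N$ \cite[Section 2b]{Se}. So the relation depends only on the class of $\gamma$ in $G_0(N)$. It has three properties.

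{\em (a) If $\gamma\sim\rho$ and $\gamma'\sim\rho'$, then $\gamma\bullet\gamma'\sim\rho\rho'$.} The map (F3) turns $b$ into a closed $\rho$-twisted morphism from $0\bullet\gamma'$ to $\gamma\bullet\gamma'$, with the same reduction. Since $0\bullet\gamma'$ is equivalent to $\gamma'$, we also have a $\rho'$-twisted morphism from $0$ to $0\bullet\gamma'$ of the required kind. Compose the two.

{\em (b) Every $\gamma$ is related to some $\rho$.} Suppose that $b$ is closed modulo $N^j$, which is possible for $j=1$. Then $\delta_{\gamma,0}(b)$ defines an obstruction in $H^{\odd}(E)\otimes N^j/N^{j+1}$. Composing $b$ with a cocycle representing $e$ multiplies the obstruction by $\pm e$. By \eqref{eq:e}, we may therefore assume that it lies in degree $3$. Multiplying $\rho$ by a character congruent to $1+\eta$, with $\eta\in H^1(E)\otimes N^j/N^{j+1}$, changes the obstruction by $\pm\eta\smile e$. Choose $\eta$ to cancel it, and then correct $b$ so that it is closed modulo $N^{j+1}$.

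{\em (c) If $0\sim\rho$, then $\rho=1$.} Suppose that $\rho\equiv1+\eta$ mod $N^{j+1}$, with $\eta$ as before. Since $H^*(E)$ is free, there is a chain level projection $\cD\to H^*(E)$. Applying it to $\delta_{0,0}(b)=0$ gives $\eta\smile e=0$, so $\eta=0$. Now use induction on $j$.

Because $G_0(N)$ is a group, (a)--(c) show that $\sim$ is the graph of a natural homomorphism
\[
G_0(N)\longrightarrow\mathit{Hom}(H_1(E),1+N)=\Gm^2(N).
\]
If $N^2=0$ and $\gamma\sim1+\eta$, projecting to cohomology as in (c) gives $[\gamma]|E=\pm\eta\smile e$. So the homomorphism is an isomorphism on tangent spaces, and hence an isomorphism of buds.
\end{proof}

\subsection{Rigidity}
We now show that the congruence and the initial condition determine the formal group. The argument is in the spirit of Dwork's and Katz's work on unit roots.

\begin{lemma}\label{th:rigid}
Any two commutative two-dimensional formal group laws over $\bZ[z^{\pm1}]$ which satisfy the conclusions of Lemma \ref{th:pf} and Proposition \ref{th:cusp} are strictly isomorphic.
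\end{lemma}

\begin{proof}
Let $\ell$ be the logarithm of such a law. Fix a prime $p$, and put $\mathcal O=\bZ_p[[z]][z^{-1}]$. Let $\mathcal U_n$ be the set of matrices $\Psi\in\mathit{GL}_2(\bZ_p[[z]])$, with $\Psi(0)=1$, such that the componentwise exponential $\exp(\Psi^{-1}\ell)$ has coefficients in $\mathcal O$ up to degree $n$. This condition is invariant under strict isomorphisms of $n$-buds.

We claim that $\mathcal U_n$ is nonempty. Take a bud over $\bZ[z]$ as in Proposition \ref{th:cusp}. Using the action of $\mathit{GL}_2(\bZ)$ on $\Gm^2$, we can make the isomorphism at $z=0$ strict. After a change of coordinates, the reduction then equals the bud of $\Gm^2$. The Lazard ring is a polynomial ring over the ring classifying $n$-buds \cite{Ha}, so our bud extends to a formal group law over $\bZ[z]$ which reduces to $\Gm^2$. Over $\bZ_p[[z]]$, that law is a $p$-divisible group with \'etale Cartier dual \cite{Ta}. It is therefore isomorphic to $\Gm^2$, by an isomorphism which reduces to the identity at $z=0$. If $\Psi^{-1}$ is the linear term of that isomorphism, then $\Psi\in\mathcal U_n$.

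Each coefficient of $\exp(\Psi^{-1}\ell)$, as a series in $z$ and the group coordinates, is a polynomial in finitely many coefficients of $\Psi$. So the $\mathcal U_n$ form a decreasing sequence of closed subsets of a compact space. Choose $\Psi$ in their intersection. Then
\begin{equation}\label{eq:mult}
\ell=\Psi\log(1+y),
\end{equation}
where $y$ is an invertible change of coordinates over $\mathcal O$.

Restrict \eqref{eq:mult} to the two coordinate axes, and take $n$ times the coefficient of $s^n$. This gives a matrix identity $a_n=\Psi w_n$. Since $\vartheta\log(1+y)=\vartheta y/(1+y)$ is integral, we have $\vartheta w_n\equiv0$ mod $n$. Next, write a component of $1+y$ on an axis as $\prod_d(1-b_ds^d)^{-1}$, with $b_d\in\mathcal O$. The corresponding entry of $w_n$ is $\sum_{d|n}d\,b_d^{n/d}$. So, modulo $p$, the matrix $w_{p^k}$ is obtained from $w_1=\Psi^{-1}$ by raising all entries to the power $p^k$. It is therefore invertible modulo $p^k$. Now
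\[
0\equiv\cP a_{p^k}\equiv(\cP\Psi)\,w_{p^k}\pmod{p^k}
\]
for all $k$, so $\cP\Psi=0$. The only power series solution with $\Psi(0)=1$ is the scalar matrix
\[
\Psi=\sum_{d\geq0}\binom{2d}{d}^2z^d .
\]

A second law, with logarithm $\tilde\ell$, thus satisfies \eqref{eq:mult} with the same $\Psi$. The strict isomorphism $\tilde\ell^{-1}\circ\ell=\tilde y^{-1}\circ y$ has coefficients in $\bQ[z^{\pm1}]\cap\mathcal O=\bZ_{(p)}[z^{\pm1}]$. Since $p$ was arbitrary, it is defined over $\bZ[z^{\pm1}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:elliptic}]
Consider the quadrics
\[
Q_1=zx_0^2+x_1^2+x_2x_3,\qquad Q_2=x_0x_1+x_2^2+x_3^2
\]
over $\bZ[z]$. They are irreducible and non-proportional over every residue field, so they define a flat family of curves. By Stienstra's theorem \cite[Theorem 1]{St}, the formal Picard group of that family has a formal group law over $\bZ[z]$ with logarithm $\sum_n\pi_{n-1}(z)s^n/n$, where $\pi_m(z)$ is the coefficient of $(x_0x_1x_2x_3)^m$ in $(Q_1Q_2)^m$. To obtain that monomial, one must use all four squares equally often. Hence
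\[
\pi_{n-1}(z)=\sum_dr_d^2z^d,\qquad r_d=\frac{(n-1)!}{(n-1-2d)!\,(d!)^2},
\]
where terms containing the factorial of a negative number are zero. At $z=0$ the logarithm is $-\log(1-s)$, so the law is multiplicative there. For $d\geq1$, the integer $M=(n-1)!/((n-2d)!\,d!\,(d-1)!)$ satisfies
\[
d\,r_d=(n-2d)M,\qquad d\,M=(n+1-2d)r_{d-1}.
\]
So $d\,r_d\equiv2(2d-1)r_{d-1}$ mod $n$. Squaring gives $\cP\pi_{n-1}\equiv0$ mod $n$.

Lemma \ref{th:rigid} now identifies $F_X$ with the product of two copies of this law, over $\bZ[z^{\pm1}]$. Set $z=1$.
\end{proof}

\section{A noncommutative example}\label{sec:noncomm}

Seidel identified the first possible obstruction to commutativity with a four-point Gromov-Witten invariant. To prove Theorem \ref{th:noncomm}, we check that this obstruction cannot be removed by an equivalence, and then find a Fano variety where it is nonzero. Coefficients are in $\bF_2$, and $q^A=1$.

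\subsection{The obstruction}
We recall the following from \cite[Sections 4f and 7f]{Se}. The data can be chosen so that $\beta^{d,0}=\beta^{0,d}$. There is a nullhomotopy $\kappa$ of $\beta^{1,1}(a;b)+\beta^{1,1}(b;a)$ such that
\begin{align*}
K(a,b;c)={}&\beta^{2,1}(a,b;c)+\beta^{1,2}(c;a,b)+\kappa(\mu^2(a,b);c)\\
&+\mu^2(\kappa(a;c),b)+\mu^2(a,\kappa(b;c))
\end{align*}
is a chain map. This map comes from a degree one family of four-pointed spheres, so it induces the four-point Gromov-Witten invariant on cohomology. That comparison is a chain homotopy, and hence also applies with $\bF_2$-coefficients.

\begin{lemma}\label{th:obstruction}
Suppose that $\xi_1,\xi_2\in H^{\odd}(X;\bF_2)$ satisfy $\xi_1\ast\xi_1=0$ and $\langle\xi_1,\xi_1,\xi_2,\cdot\rangle_4\neq0$. Then $\MC(X;N)$ is not commutative for $N=(s,\epsilon)\subset\bF_2[s,\epsilon]/(s^3,\epsilon^2)$.
\end{lemma}

\begin{proof}
Use the same notation for cocycle representatives, and choose $\xi'$ with $\mu^1(\xi')=\mu^2(\xi_1,\xi_1)$. Then $\gamma_1=s\xi_1+s^2\xi'$ and $\gamma_2=\epsilon\xi_2$ are Maurer-Cartan elements. So are
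\[
\gamma=\gamma_1\bullet\gamma_2,\qquad\tilde\gamma=\gamma_2\bullet\gamma_1+s^2\epsilon K(\xi_1,\xi_1;\xi_2).
\]
Both $\gamma-\tilde\gamma$ and $\delta_{\gamma,\tilde\gamma}(\kappa(\gamma_1;\gamma_2))$ expand to
\begin{align*}
&\beta^{1,1}(\gamma_1;\gamma_2)+\beta^{1,1}(\gamma_2;\gamma_1)\\
&\quad+s^2\epsilon\big(\kappa(\mu^2(\xi_1,\xi_1);\xi_2)+\mu^2(\kappa(\xi_1;\xi_2),\xi_1)+\mu^2(\xi_1,\kappa(\xi_1;\xi_2))\big).
\end{align*}
So $\gamma$ and $\tilde\gamma$ are equivalent. By Lemma \ref{th:minimal}, equivalent elements have the same image under $R_*$. Therefore
\[
R_*(\gamma_1\bullet\gamma_2)-R_*(\gamma_2\bullet\gamma_1)=s^2\epsilon\,[K(\xi_1,\xi_1;\xi_2)]\neq0,
\]
and the two products are inequivalent.
\end{proof}

\subsection{The example}
Ottem and Rennemo \cite{OR} constructed a smooth Fano sixfold $Y$ with a class in $H^3(Y;\bF_2)$ whose cup square is nonzero. Let $M=Y\times Y$, and let $x,y$ be the pullbacks of that class from the two factors. Then $x^2y\neq0$, so there is a homogeneous class $w$ with $\int_Mx^2yw=1$.

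\begin{proof}[Proof of Theorem \ref{th:noncomm}]
Take $X=M\times\bC P^1$, and let $h$ be the generator of $H^2(\bC P^1)$. Set $\xi_1=x(1+h)$ and $\xi_2=yh$. The K\"unneth formula for the quantum product gives
\[
\xi_1\ast\xi_1=(x\ast x)\otimes(1+h\ast h)=0.
\]
By symmetry, the mixed terms in the following expression cancel modulo $2$:
\[
\langle\xi_1,\xi_1,\xi_2,wh\rangle_4=\langle x,x,yh,wh\rangle_4+\langle xh,xh,yh,wh\rangle_4 .
\]
For degree reasons, the first summand only involves $A=0$, where four-point invariants vanish. The second involves classes with $c_1(A)=2$. Use a product almost complex structure, and represent the four copies of $h$ by distinct points. Curves which are constant in the $\bC P^1$ direction do not contribute. The only other effective class with $c_1(A)=2$ is that of $\{\mathit{point}\}\times\bC P^1$. Its curves are regular, and their evaluation cycle is the small diagonal of $M^4$ times $(\bC P^1)^4$. It contributes $\int_Mx^2yw=1$. So Lemma \ref{th:obstruction} applies, and the ring in that Lemma satisfies $N^4=0$.
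\end{proof}

\end{document}
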